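\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bz}{\mathbb Z}
\newcommand{\br}{\mathbb R}
\newcommand{\bc}{\mathbb C}
\newcommand{\bn}{\mathbb N}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{On Riesz bases of exponentials for Cantor measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Cantor measure with two digits and contraction ratio $\rho$ has an orthonormal basis of exponentials only when $1/\rho$ is an even integer, and it has no Fourier frame when $1/\rho$ is an odd integer. We prove that it has a Riesz basis of exponentials for every transcendental $\rho<1/2$. The frequencies are integers, and the Riesz bounds do not depend on $\rho$. The same holds for any spectral set of integer digits, provided the pieces of the Cantor set are disjoint. We also show that almost every homogeneous self-similar measure on the line with equal weights and disjoint pieces has a Riesz basis of exponentials. The main step is a completion theorem: an arbitrary subspace of a finite tensor power can be completed, inside a larger tensor power, to a Riesz basis by adding characters, with bounds independent of the subspace and of the number of factors.
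\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Some singular measures admit Fourier series: every square integrable function has a unique, unconditionally convergent expansion in a fixed system of exponentials. This is so when the system is an orthonormal basis and, more generally, when it is a Riesz basis.

\begin{definition}
Let $C\geq1$. A family $(f_i)$ in a Hilbert space is a {\it $C$-Riesz sequence} if
$$C^{-1}\|x\|_{\ell^2}\leq\Big\|\sum_i x_if_i\Big\|\leq C\|x\|_{\ell^2}$$
for all finitely supported $x$. It is a {\it $C$-Riesz basis} if it is also complete. Put $e_\lambda(x):=e^{2\pi i\lambda x}$. A probability measure $\mu$ on $\br$ is {\it spectral} if $L^2(\mu)$ has an orthonormal basis $\{e_\lambda\,|\,\lambda\in\Lambda\}$. The system is a {\it Fourier frame} if $\sum_{\lambda\in\Lambda}|\ip f{e_\lambda}|^2$ is comparable to $\|f\|^2$ on $L^2(\mu)$.
\end{definition}

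For $0<\rho<1$ and a finite set $A\subset\br$, let $\mu_{\rho,A}$ be the distribution of $\sum_{k\geq1}\rho^ka_k$, where the $a_k$ are independent and uniform in $A$. The basic case is the Bernoulli convolution $\mu_\rho:=\mu_{\rho,\{0,1\}}$, which lives on a Cantor set when $\rho<1/2$.

Jorgensen and Pedersen \cite{JP98} discovered that $\mu_{1/4}$ is spectral and that $\mu_{1/3}$ is not. Dutkay, Han and Sun \cite{DHS09} described the maximal orthogonal families for $\mu_{1/4}$ by labelings of a binary tree, and gave conditions for their completeness. Many more spectral measures are now known \cite{Str00,LW02,DHL19}. Orthogonality is nevertheless exceptional. Dai \cite{Dai12} proved that $\mu_\rho$ is spectral only if $1/\rho$ is an even integer, and with the digits $0,\dots,q-1$ one needs $1/\rho$ to be a multiple of $q$ \cite{DHL14}.

One would therefore like to know whether the other Cantor measures have nonorthogonal Fourier series. The question goes back to Strichartz \cite{Str00} for $\rho=1/3$, and it is discussed for general self-similar measures in \cite{DHW11,HLL13}. The closest positive results concern measures designed for the purpose. He, Lai and Lau \cite{HLL13} obtained Riesz bases for convolutions of spectral measures with discrete measures. Lai and Wang \cite{LW17} constructed frames for infinite convolutions whose successive levels are closer and closer to being spectral, and these frames are Riesz bases \cite{DEL21}. For $\mu_{1/3}$ there are Riesz sequences of maximal Beurling dimension \cite{DEL21}.

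The recent results on self-similar measures are negative. De Dios Pont, Liehr and Taylor \cite{DLT26} and Fu, Song and Wang \cite{FSW26} showed that $\mu_\rho$ has no Fourier frame when $1/\rho$ is an odd integer. There is no frame when $\rho>1/2$ either \cite{WT26,Wan26}. To our knowledge, no non-spectral $\mu_\rho$ was known to have a Riesz basis of exponentials.

The purpose of this paper is to show that all but countably many of the Cantor measures $\mu_\rho$ have one. In Section 3 we prove that {\it if $D\subset\bz$ is a finite spectral set, $\rho$ is transcendental, and the pieces of the Cantor set are disjoint, then $L^2(\mu_{\rho,D})$ has a Riesz basis of exponentials with integer frequencies and with bounds depending only on $D$} (Theorem \ref{thmain}). In particular, for transcendental $\rho$, the measure $\mu_\rho$ has such a basis if and only if $\rho<1/2$ (Corollary \ref{corcons}).

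A Riesz basis is much harder to obtain than a frame, because no redundancy is allowed. For instance, every set of finite Lebesgue measure has a Fourier frame \cite{NOU16}, while some bounded sets have no Riesz basis of exponentials \cite{KNO23}. Our construction starts from Walsh-type functions of the digits, which we call characters. Each character is close to the span of a finite Riesz sequence of exponentials. This uses the transcendence of $\rho$ and the theorems of Marcus, Spielman and Srivastava \cite{MSS15}, which were applied to exponentials earlier in \cite{NOU16,DEL21}. That span also contains a large subspace over which we have no control, and the later exponentials must not cover it a second time. The main new step, Theorem \ref{thcomp}, says that {\it every} subspace can be completed by characters, with uniform bounds. The new characters are then approximated in their turn.

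The proof of Theorem \ref{thcomp} borrows two ideas from quantum computation. One is that arbitrary operators can be realized in bounded depth when auxiliary registers are free, as in the theorem of Nehoran, Slote and Yuen \cite{NSY26}. The other is the clock construction of Feynman and Kitaev \cite{KSV02}.

In Section 4 we allow real digits and obtain Riesz bases for almost every separated pair $(\rho,A)$. In Section 5 we show that some condition on integer digits is needed, and that ours is the exact one for three digits. Apart from the cases quoted above, the problem for algebraic $\rho$ is not settled here.

\section{Preliminaries}

In this section we fix notation and collect the facts that will be used. Inner products are linear in the first variable, and $ff^*$ is the operator $g\mapsto\ip gf f$.

\begin{definition}
Let $A\subset\br$ have $q\geq2$ elements and let $K$ be the support of $\mu=\mu_{\rho,A}$. The {\it cells of level $n$} are the sets
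$$\sum_{k=1}^n\rho^ka_k+\rho^nK,\quad(a_1,\dots,a_n\in A).$$
The pair $(\rho,A)$ is {\it separated} if the $q$ cells of level $1$ are disjoint.
\end{definition}

For a separated pair there is $\delta>0$ such that distinct cells of level $n$ are at distance at least $\delta\rho^n$, for all $n$. In particular $q\rho\leq1$. With $s:=\log q/\log(1/\rho)$, the measure $\mu$ is a multiple of the Hausdorff measure $\mathcal H^s$ on $K$, and $\mu(B(y,r))$ is comparable to $r^s$ for $y\in K$ and $r\leq1$ \cite{Hut81}. The next lemma is close to results of Elekes, Keleti and M\'ath\'e \cite{EKM10}.

\begin{lemma}\label{lemover}
Let $(\rho,A)$ be separated. If $\mu(K+t)>0$, then $t=\sum_{k=1}^n\rho^k(a_k-a_k')$ for some $n$ and some $a_k,a_k'\in A$.
\end{lemma}

\begin{proof}
If $u$ is the leftmost point of a cell of level $m$, then $K$ does not meet $(u-\delta\rho^m,u)$. So, for $\delta\rho^{m+1}\leq\tau<\delta\rho^m$, the interval $[u,u+\delta\rho^{m+1})$ does not meet $K+\tau$. Summing over the cells gives $\mu(K\setminus(K+\tau))\geq\mu([\min K,\min K+\delta\rho))$. Negative $\tau$ are treated with rightmost points. Hence
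\begin{equation}\label{eqinf}
\inf_{0<|\tau|<\delta}\mu(K\setminus(K+\tau))>0.
\end{equation}

Put $K':=K+t$. The density theorem for the restriction of $\mathcal H^s$ to $K\cup K'$ gives a point $x\in K\cap K'$ with
\begin{equation}\label{eqdens}
\mathcal H^s((K\triangle K')\cap B(x,r))=o(r^s),\quad(r\to0).
\end{equation}
By the lower bound on the measure of balls, every point of $K$ at distance $O(r)$ from $x$ is at distance $o(r)$ from $K'$, and conversely.

Let $u_n$ be the leftmost point of the cell of level $n$ that contains $x$. Let $u_n'$ be the smallest point of $K'$ in $[u_n-\frac12\delta\rho^n,\infty)$. Since $K$ misses $(u_n-\delta\rho^n,u_n)$, we have $u_n'-u_n=o(\rho^n)$. Thus $K'$ misses $[u_n'-\frac13\delta\rho^n,u_n')$ for large $n$.

Fix $l$ with $\rho^l\diam K<\delta/3$. Then $u_n$ and $u_n'$ are the leftmost points of cells $Q\subset K$ and $Q'\subset K'$ of level $n+l$, so $Q'=Q+u_n'-u_n$. For large $n$ the set $Q$ meets no other cell of $K'$ of that level. Rescaling \eqref{eqdens}, we obtain $\mu(K\setminus(K+\tau_n))\to0$, where $\tau_n:=\rho^{-n-l}(u_n'-u_n)\to0$. By \eqref{eqinf}, $\tau_n=0$ for large $n$. Then $Q=Q'$, which is the assertion.
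\end{proof}

\begin{definition}\label{defchar}
Let $D\subset\bz$ have $q\geq2$ elements and carry the uniform probability measure. For $t\in\br$, let $v(t)\in L^2(D)$ be the unit vector $d\mapsto e^{2\pi itd}$. The set $D$ is {\it spectral} if there are $t_0=0,t_1,\dots,t_{q-1}$ such that the vectors $v(t_j)$ are orthonormal. In this case $(v(t+t_j))_j$ is an orthonormal basis for every $t$.

Let $H:=L^2(D^\bn)$, with the product measure. Let $V_n=L^2(D)^{\otimes n}$ be the subspace of functions of the first $n$ coordinates, and let $P_n$ be the orthogonal projection onto $V_n$. Thus $V_0=\bc1$. A {\it character} is a unimodular multiple of a function $v(s_1)\otimes\dots\otimes v(s_n)$, with $n\geq0$ and $s_k\in\br$.
\end{definition}

For example, $\{0,\dots,q-1\}$ is spectral, with $t_j=j/q$. The following lemma of Paley and Wiener is a consequence of the Neumann series.

\begin{lemma}\label{lempw}
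Let $(f_i)$ be a $C$-Riesz basis of a Hilbert space $Y$. If $f_i'\in Y$ and $\|\sum x_i(f_i-f_i')\|\leq\|x\|/(2C)$ for all finitely supported $x$, then $(f_i')$ is a $2C$-Riesz basis of $Y$.
\end{lemma}

\begin{theorem}[{\cite[Corollary 1.5 and Theorem 6.1]{MSS15}}]\label{thmss}
\mbox{}
\begin{enumerate}
\item[(i)] Let $u_1,\dots,u_M$ be vectors with $\sum u_iu_i^*\leq I$ and $\|u_i\|^2\leq\kappa$. For every integer $r\geq1$, the indices can be split into $r$ sets $J$, each satisfying $\|\sum_{i\in J}u_iu_i^*\|\leq(r^{-1/2}+\kappa^{1/2})^2$.
\item[(ii)] For every $\epsilon>0$ there is an integer $r(\epsilon)$ with the following property. If $G$ is a finite self-adjoint matrix with zero diagonal, its indices can be split into $r(\epsilon)$ sets whose principal submatrices have norm at most $\epsilon\|G\|$.
\end{enumerate}
\end{theorem}

Part (i) is stated in \cite{MSS15} for $\sum u_iu_i^*=I$ in finite dimension. The version above follows by passing to the span and adding short vectors.

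\section{Main results}

Throughout this section $D\subset\bz$ is a spectral set with $q\geq2$ elements.

\begin{theorem}\label{thmain}
There is a constant $C$, depending only on $D$, with the following property. If $\rho\in(0,1)$ is transcendental and $(\rho,D)$ is separated, then there is $\Lambda\subset\bz$ such that $\{e_\lambda\,|\,\lambda\in\Lambda\}$ is a $C$-Riesz basis of $L^2(\mu_{\rho,D})$.
\end{theorem}

The first two subsections deal only with the space $H$. The ratio $\rho$ enters in the third.

\subsection{Completing a subspace by characters}

\begin{theorem}\label{thcomp}
There is a constant $C_0$, depending only on $D$, with the following property. Let $m\leq n$ and let $E$ be any subspace of $V_n\ominus V_m$. Then there are $n'>n$ and a family $\mathcal R$ of characters such that $\mathcal R$, together with any orthonormal basis of $E$, is a $C_0$-Riesz basis of $V_{n'}\ominus V_m$.
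\end{theorem}

Four lemmas precede the proof. Let $S_t:=I-2v(t)v(t)^*$, a reflection of $L^2(D)$.

\begin{lemma}\label{lemrefl}
There are an integer $L_0$ and unimodular multiples $b_j$ of the vectors $v(t_j)$, with $b_0=1$, such that every operator whose matrix in the basis $(b_j)$ is real orthogonal is a product of at most $L_0$ reflections $S_t$.
\end{lemma}

\begin{proof}
If $q=2$, take $b_1=(-i,i)$. Up to unimodular factors, the vectors $v(t)$ are all the vectors $\cos\alpha\,b_0+\sin\alpha\,b_1$, so $L_0=2$ will do.

Let $q\geq3$, and let $G$ be the group generated by the products $S_sS_t$. Fix $j\geq1$. The nonzero trigonometric polynomial $\ip{v(t)}{b_0}$ vanishes at $t_j$. So, for $t\neq t_j$ near $t_j$, a unimodular multiple of $v(t)$ equals $\cos\alpha\,b_0+\sin\alpha\,w$, with $0<\alpha<\pi/2$ and a unit vector $w\perp b_0$. The operator $S_tS_0$ rotates the plane with basis $b_0,w$ through $2\alpha$ and fixes its orthogonal complement. If $\alpha/\pi$ is irrational, then $\overline G$ contains the rotations of this plane through all angles.

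Let $t\to t_j$ along a sequence for which $\alpha/\pi$ is irrational and $w$ converges. The limit $b_j$ is a unimodular multiple of $v(t_j)$, and $\overline G$ contains all rotations of the plane with basis $b_0,b_j$. As $j$ varies, these rotations generate $SO(q)$, taken in the basis $(b_j)$.

The group $G$ is path connected, so it is a connected Lie subgroup of the unitary group \cite{Yam50}. Such a subgroup contains the commutator subgroup of its closure \cite[Chapter XVI]{Hoc65}. Since $SO(q)$ is its own commutator subgroup, $SO(q)\subset G$. Also $S_0\in O(q)\setminus SO(q)$. Hence $O(q)=\bigcup_kF_k$, where $F_k$ is the compact set of elements of $O(q)$ that are products of at most $k$ reflections $S_t$. By Baire's theorem some $F_k$ has interior in $O(q)$. Finitely many of its translates cover $O(q)$, so $O(q)=F_{L_0}$ for some $L_0$.
\end{proof}

\begin{definition}
The {\it standard basis} of $V_N$ consists of the characters $\ket x:=b_{x_1}\otimes\dots\otimes b_{x_N}$, with $x\in\bz_q^N$ and $\bz_q=\{0,\dots,q-1\}$. A vector or an operator is {\it real} if it has real entries in this basis. An operator on $V_N$ is {\it elementary} if it has an orthonormal basis of eigenvectors that are characters, with eigenvalues in $\{0,1,-1\}$.

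Split the $N$ coordinates into two sets, and let $x$ run over the standard basis for the first set. A {\it layer} is an operator of the form
$$\ket x\otimes f\longmapsto\ket x\otimes\Big(\bigotimes_kO_{x,k}\Big)f,\quad(O_{x,k}\in O(q)),$$
where $k$ runs over the second set.
\end{definition}

The inverse of a layer is a layer. For any function $F$, the map $\ket{x,y}\mapsto\ket{x,y+F(x)}$, with addition modulo $q$, is a layer. If each $O_{x,k}$ is the identity or some $S_t$, then the layer is elementary, because $S_t$ is diagonal in the basis $(v(t+t_j))_j$. By Lemma \ref{lemrefl}, {\it every layer is a product of $L_0$ elementary operators}, whatever the value of $N$.

The next lemma is a weak relative of the constant depth theorem of \cite{NSY26}. Since we can afford to lose a constant factor, there is a short proof by the device that Krivine used for Grothendieck's inequality \cite{Kri77}.

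\begin{lemma}\label{lemdepth}
There is $c>0$, depending only on $q$, with the following property. For every real operator $X$ on $V_n$ with $\|X\|\leq1$, and every $\epsilon>0$, there are $N\geq n$ and a product $U$ of $8L_0$ elementary operators on $V_N$ such that
$$\|P_nU|_{V_n}-cX\|\leq\epsilon.$$
\end{lemma}

\begin{proof}
Let $h$ be an increasing real function on $\{0,\dots,q-1\}$ with mean $0$ and variance $1$. Let $\phi:\br\to\{0,\dots,q-1\}$ be a nondecreasing map that carries the standard Gaussian distribution to the uniform one. If $g,g'$ are jointly Gaussian standard variables with correlation $z$, then
$$\mathbb E\,h(\phi(g))h(\phi(g'))=F(z):=\sum_{k\geq1}c_k^2z^k,$$
where the $c_k$ are the Hermite coefficients of $h\circ\phi$. Here $c_1=\mathbb E\,g\,h(\phi(g))>0$. So $F$ has a local inverse $\sum_{k\geq1}\kappa_kz^k$ with real coefficients. Choose $c>0$ so small that this series inverts $F$ for $|z|\leq c$ and $\sum|\kappa_k|c^k\leq1$.

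Put $\mathcal I:=\bz_q^n$ and $\Omega:=\bz_q^{\mathcal I}$. The entrywise powers $X^{\circ k}$ of the matrix $(X_{ji})_{j,i\in\mathcal I}$ are contractions, being compressions of tensor powers. Hence $B:=\sum\kappa_kc^kX^{\circ k}$ is a real contraction. Take independent standard Gaussian vectors $g,g''$ in $\br^{\mathcal I}$, and set $g':=Bg+(I-BB^*)^{1/2}g''$. Then $\xi:=(\phi(g_i))_i$ and $\xi':=(\phi(g_i'))_i$ are both uniform in $\Omega$, and
$$\mathbb E\,h(\xi_i)h(\xi_j')=F(B_{ji})=cX_{ji}.$$
The joint law of $\xi$ and $\xi'$, multiplied by $|\Omega|$, is a doubly stochastic matrix. By Birkhoff's theorem it is a convex combination of permutation matrices. Therefore, for large $M$, there are permutations $\tau_y$ of $\Omega$, indexed by $y\in\bz_q^M$, such that the matrix
\begin{equation}\label{eqmatrix}
X'_{ji}:=\frac1{|\Omega|q^M}\sum_{\omega\in\Omega}\sum_y h(\omega_i)\,h((\tau_y\omega)_j)
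\end{equation}
satisfies $\|X'-cX\|\leq\epsilon$.

Let $N:=n+2|\mathcal I|+M$, and write the standard basis of $V_N$ as $\ket{i,\omega,\omega',y}$, with $i\in\mathcal I$ and $\omega,\omega'\in\Omega$. Let $\mathbf 1_i\in\Omega$ be the indicator of $i$. Two layers perform
$$\ket{i,0,0,0}\mapsto\ket{i,\mathbf 1_i,0,0}\mapsto\ket{0,\mathbf 1_i,0,0}$$
for all $i$. Choose $O\in O(q)$ with $Ob_0=q^{-1/2}\sum b_j$ and $Ob_1=q^{-1/2}\sum h(j)b_j$. A third layer applies $O$ to every coordinate of the second and fourth groups. The product $W$ of these three layers satisfies
$$W\ket{i,0,0,0}=(|\Omega|q^M)^{-1/2}\sum_{\omega,y}h(\omega_i)\ket{0,\omega,0,y}.$$
Define $W'$ in the same way, with the second and third groups interchanged. Finally, let $\Pi$ be a product of two layers that perform
$$\ket{0,\omega,0,y}\mapsto\ket{0,\omega,\tau_y\omega,y}\mapsto\ket{0,0,\tau_y\omega,y}.$$
Then $U:=(W')^{-1}\Pi W$ is a product of eight layers, and the matrix of $P_nU|_{V_n}$ is \eqref{eqmatrix}.
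\end{proof}

\begin{lemma}\label{lemclock}
There are $r\geq1$, nonzero numbers $\beta,\alpha_0,\alpha_1,\alpha_{-1}$ and characters $w_0,w_1,w_{-1}\in V_r$ with the following property. Put $o:=b_0^{\otimes r}$ and $\iota:=b_1^{\otimes r}$. For each $\sigma\in\{0,1,-1\}$, the vector
$$w_\sigma-\alpha_\sigma(\iota-\sigma\beta o)$$
is orthogonal to both $o$ and $\iota$.
\end{lemma}

\begin{proof}
The function $\psi(t):=\ip{v(t)}{b_0}/\ip{v(t)}{b_1}$ is meromorphic, is not identically zero, and vanishes at $t_1$. Let $J$ be the set of real $t$ at which its numerator and denominator are both nonzero. Let $\Psi\subset\bc\setminus\{0\}$ be the group generated by the quotients $\psi(s)/\psi(s')$, with $s,s'\in J$. We claim that $-1\in\Psi$.

Suppose first that $\psi'/\psi$ is real on $J$. Fix $s_0\in J$. Then $\psi/\psi(s_0)$ is real near $s_0$, hence on all of $J$. It is not constant, so $\Psi$ contains an interval of positive numbers, and therefore all positive numbers. For all $t$ outside a discrete set, Parseval's identity gives
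$$0=\ip{b_1}{b_0}=\sum_j|\ip{v(t+t_j)}{b_1}|^2\,\psi(t+t_j).$$
So $\Psi$ also contains a negative number, and $-1\in\Psi$.

Suppose next that $\psi'/\psi$ is not real at some $s_1\in J$. Near $t_1$ we have $\psi'(t)/\psi(t)=k/(t-t_1)+O(1)$ with an integer $k\geq1$. So there is $s_2\in J$ such that the values of $\psi'/\psi$ at $s_1$ and $s_2$ are linearly independent over $\br$. The map $(s,s')\mapsto\psi(s)\psi(s')$ is then open near $(s_1,s_2)$. Thus $\Psi$ is an open subgroup of $\bc\setminus\{0\}$, hence the whole group. This proves the claim.

Write $-1=\prod_{k=1}^r\psi(s_k)/\psi(s_k')$. Take $w_0:=\iota$, $w_1:=\bigotimes v(s_k)$, $w_{-1}:=\bigotimes v(s_k')$, $\beta:=\prod\psi(s_k')$ and $\alpha_\sigma:=\ip{w_\sigma}\iota$.
\end{proof}

\begin{lemma}\label{lemreal}
Let $E$ be a subspace of $Y:=V_n\ominus V_m$. There are real orthonormal vectors $f_1,\dots,f_l\in Y$ which, together with any orthonormal basis of $E$, form a $2$-Riesz basis of $Y$.
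\end{lemma}

\begin{proof}
The space $Y$ is spanned by standard basis vectors. Let the bar denote conjugation of the coefficients in this basis. The bilinear form $\ip f{\bar g}$ is symmetric, so Takagi's factorization gives an orthonormal basis $(g_a)$ of $E$ with $\ip{g_a}{\bar g_b}=s_a\delta_{ab}$ and $s_a\geq0$. The real vectors $x_a:=(g_a+\bar g_a)/2$ satisfy
$$\ip{g_a}{x_b}=\ip{x_a}{x_b}=\tfrac12(1+s_a)\delta_{ab}.$$
Let $W$ be their span. Then $\dim W=\dim E$, and the projection of $g_a$ onto $W$ is $x_a$. So the projection of any $g\in E$ onto $W$ has norm at least $\|g\|/\sqrt2$. It follows that $|\ip gf|\leq\|g\|\|f\|/\sqrt2$ for $g\in E$ and $f\in Y\ominus W$. Since $1-1/\sqrt2>1/4$, any real orthonormal basis of $Y\ominus W$ will do.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thcomp}]
Take $Y$ and $f_1,\dots,f_l$ from Lemma \ref{lemreal}. Choose distinct standard basis vectors $a_1,\dots,a_l$ of $V_n$. Let $X$ send $a_i$ to $f_i$ and the other standard basis vectors to $0$. Apply Lemma \ref{lemdepth} with $\epsilon=c/4$, and write $U=G_2\cdots G_L$, where $L:=8L_0+1$ and the $G_j$ are elementary on $V_N$. Let $G_1$ be the orthogonal projection of $V_N$ onto $Y$, which is also elementary. By Lemma \ref{lempw}, the vectors
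\begin{equation}\label{eqfprime}
f_i':=c^{-1}G_1G_2\cdots G_La_i,
\end{equation}
together with an orthonormal basis of $E$, form a $4$-Riesz basis of $Y$.

We now add $L$ groups of $r$ coordinates, which serve as a clock. Put $n':=N+rL$. In the notation of Lemma \ref{lemclock}, define
$$k_j:=\iota^{\otimes j}\otimes o^{\otimes(L-j)}\quad(0\leq j\leq L),$$
$$k_j^\sigma:=\iota^{\otimes(j-1)}\otimes w_\sigma\otimes o^{\otimes(L-j)}\quad(1\leq j\leq L).$$
Since $k_0=1$, we have $V_N\otimes k_0=V_N$. There is an orthogonal decomposition
$$V_{n'}\ominus V_m=Y\oplus Y',\qquad Y':=Z\oplus\bigoplus_{j=1}^L(V_N\otimes k_j),$$
where $Z$ is spanned by the remaining standard basis vectors. For each $j$, fix an orthonormal basis $\mathcal U_j$ of $V_N$ consisting of characters that are eigenvectors of $G_j$. Let $\mathcal R$ consist of the following characters:
\begin{enumerate}
\item[(a)] the standard basis vectors in $Z$;
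\item[(b)] the vectors $u\otimes k_j^\sigma$, where $1\leq j\leq L$, $u\in\mathcal U_j$ and $G_ju=\sigma u$;
\item[(c)] the vectors $a_i\otimes k_L$, where $1\leq i\leq l$.
\end{enumerate}
By Lemma \ref{lemclock}, the vectors in (b) satisfy
\begin{equation}\label{eqstep}
\alpha_\sigma^{-1}u\otimes k_j^\sigma\in u\otimes k_j-\beta\,G_ju\otimes k_{j-1}+Z.
\end{equation}
Since $G_1$ has range $Y$, all of $\mathcal R$ lies in $Y\oplus Y'$.

Define an operator $\Theta$ on $Y\oplus Y'$ as the identity on $Y\oplus Z$, and by $\Theta(u\otimes k_j):=\alpha_\sigma^{-1}u\otimes k_j^\sigma$ for $u,j,\sigma$ as in (b). On each of the $3L$ subspaces $\ker(G_j-\sigma)\otimes k_j$ it is $|\alpha_\sigma|^{-1}$ times an isometry. So $\|\Theta\|$ is bounded in terms of $D$. By \eqref{eqstep}, the operator $I-\Theta$ maps $V_N\otimes k_j$ into $V_N\otimes k_{j-1}+Z$ for $j\geq2$, and into $Y\oplus Z$ for $j=1$. Hence $(I-\Theta)^{L+1}=0$, and $\Theta^{-1}=\sum_{j=0}^L(I-\Theta)^j$ is also bounded in terms of $D$. It is therefore enough to prove the assertion for the image of our family under $\Theta^{-1}$.

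The basis of $E$ is fixed by $\Theta^{-1}$. The vectors in (a) and (b) become an orthonormal basis of $Y'$, up to the factors $\alpha_\sigma$. For (c), note that \eqref{eqstep} and linearity give
$$y\otimes k_j-\beta\,G_jy\otimes k_{j-1}\in\Theta Y',\quad(y\in V_N,\ 1\leq j\leq L).$$
We use this for $j=L,L-1,\dots,1$ in turn. With \eqref{eqfprime} we obtain
$$\Theta^{-1}(a_i\otimes k_L)=c\beta^Lf_i'+y_i,\qquad y_i\in Y'.$$
The vectors $a_i\otimes k_L$ are orthonormal, so $\|\sum x_iy_i\|\leq\|\Theta^{-1}\|\|x\|$.

Thus the operator that takes coefficients to linear combinations of the transformed family is block triangular with respect to $Y\oplus Y'$. One diagonal block corresponds to the basis of $E$ together with the $c\beta^Lf_i'$. The other corresponds to the rescaled orthonormal basis of $Y'$. Both are invertible. Their norms, the norms of their inverses and the norm of the off-diagonal block are bounded in terms of $D$. This proves the theorem.
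\end{proof}

\subsection{Sets that contain a Riesz basis}

For a set $\mathcal E$ of unit vectors in $H$, let $\mathcal C(\mathcal E)$ be the closure, in operator norm, of the convex cone generated by $\{ee^*\,|\,e\in\mathcal E\}$.

\begin{theorem}\label{thcrit}
Suppose that $pp^*\in\mathcal C(\mathcal E)$ for every character $p$. Then $\mathcal E$ contains a $C$-Riesz basis of $H$, where $C$ depends only on $D$.
\end{theorem}

We first replace a single character by a block of vectors from $\mathcal E$.

\begin{lemma}\label{lemblock}
For every $\eta\in(0,1)$ there is $C_1=C_1(\eta)$ with the following property. Let $p\in V_n$ be a unit vector with $pp^*\in\mathcal C(\mathcal E)$, and let $\epsilon\in(0,1)$. Then there are $n'>n$ and finite families $(e_i)_{i\in J}$ in $\mathcal E$ and $(f_i)_{i\in J}$ in $\bc p\oplus(V_{n'}\ominus V_n)$ such that
\begin{enumerate}
\item[(i)] $\sum_{i\in J}\|e_i-f_i\|^2\leq\epsilon^2$;
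\item[(ii)] $(f_i)$ is a $C_1$-Riesz sequence;
\item[(iii)] the span of $(f_i)$ contains a vector $p+\zeta$ with $\zeta\in V_{n'}\ominus V_n$ and $\|\zeta\|\leq\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $r_0:=r(\eta^2/48)$ be as in Theorem \ref{thmss}(ii). Put
$$\tau:=\sqrt{12r_0}/\eta,\qquad C_1:=4\tau,\qquad\epsilon':=\epsilon/(5\tau).$$
Let $\kappa\in(0,1)$ be small. Using rational weights, we find an integer $r$ and vectors $e_1,\dots,e_M\in\mathcal E$, possibly with repetitions, such that
\begin{equation}\label{eqcone}
\Big\|\frac1r\sum_ie_ie_i^*-\tau^2pp^*\Big\|\leq\kappa.
\end{equation}
Write $e_i=m_ip+y_i+z_i$, with $y_i\in V_n\ominus\bc p$ and $z_i\perp V_n$. By \eqref{eqcone},
$$\frac1r\sum|m_i|^2\geq\tau^2-\kappa,\qquad\frac1r\sum\|y_i\|^2\leq\kappa q^n.$$
Let $J_0$ be the set of indices with $\|y_i\|\leq\epsilon'|m_i|$. The other indices contribute at most $\kappa q^n/\epsilon'^2$ to the first sum. So, for $\kappa$ small enough,
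\begin{equation}\label{eqmass}
\sum_{i\in J_0}|m_i|^2\geq r\tau^2/2.
\end{equation}

Case I: $\|z_i\|<\eta/2$ for some $i\in J_0$. Then $1\leq\frac54|m_i|^2+\frac14$, so $|m_i|\geq\frac12$. Take $J:=\{i\}$, $f_i:=m_ip+P_{n'}z_i$ and $\zeta:=P_{n'}z_i/m_i$, with $n'$ large.

Case II: $\|z_i\|\geq\eta/2$ for all $i\in J_0$. The vectors $u_i:=\tau^{-1}m_ip+z_i$ are the images of the $e_i$ under the contraction $\tau^{-1}pp^*+I-P_n$. So $\|u_i\|\leq1$, and $\sum u_iu_i^*\leq2rI$ by \eqref{eqcone}. Apply Theorem \ref{thmss}(i) to the vectors $u_i/\sqrt{2r}$, $i\in J_0$. It splits $J_0$ into $r$ sets, on each of which
$$\Big\|\sum u_iu_i^*\Big\|\leq(\sqrt2+1)^2<6.$$
By \eqref{eqmass}, one of these sets, say $J_1$, has $\sum_{J_1}|m_i|^2\geq\tau^2/2$. The operator bound shows that $\sum_{J_1}|m_i|^2\leq6\tau^2$, and that the Gram matrix of $(z_i)_{i\in J_1}$ lies between $0$ and $6I$.

The diagonal entries of this Gram matrix are at least $\eta^2/4$, and its off-diagonal part has norm at most $6$. Theorem \ref{thmss}(ii) splits $J_1$ into $r_0$ sets, on each of which the Gram matrix is at least $(\eta^2/8)I$. One of them, say $J$, has
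$$\sum_{i\in J}|m_i|^2\geq\frac{\tau^2}{2r_0}=\frac6{\eta^2}.$$
Choose $n'$ so large that the vectors $z_i':=P_{n'}z_i$, $i\in J$, have Gram matrix at least $(\eta^2/16)I$ and satisfy $\sum_J\|z_i-z_i'\|^2\leq\epsilon^2/2$. Their Gram matrix is still at most $6I$. Put $f_i:=m_ip+z_i'$.

Since $\sum_J\|y_i\|^2\leq6\tau^2\epsilon'^2\leq\epsilon^2/2$, we have (i). The Gram matrix of $(f_i)$ lies between $(\eta^2/16)I$ and $(6\tau^2+6)I$, which gives (ii). Finally,
$$\frac{\sum_J\overline{m_i}f_i}{\sum_J|m_i|^2}=p+\zeta,\qquad\zeta:=\frac{\sum_J\overline{m_i}z_i'}{\sum_J|m_i|^2},\qquad\|\zeta\|^2\leq\frac6{\sum_J|m_i|^2}\leq\eta^2.$$
This is (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thcrit}]
Let $\eta:=1/(2C_0)$ and $C_1:=C_1(\eta)$. We construct integers $n_0<n_1<\cdots$ and finite families of characters $\mathcal R_s\subset V_{n_s}$. Start with $n_0:=0$ and $\mathcal R_0:=\{1\}$.

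Given $n_s$ and $\mathcal R_s$, apply Lemma \ref{lemblock} to the elements $p$ of $\mathcal R_s$, one after another. The first application uses $n=n_s$, and each later one uses as $n$ the number $n'$ from the preceding one. This gives vectors $e_{p,i}$, $f_{p,i}$, $\zeta_p$, and mutually orthogonal spaces $W_p=V_{n'}\ominus V_n$. The tolerances $\epsilon_p$ are chosen so that, over the whole construction,
\begin{equation}\label{eqtol}
\sum_p\epsilon_p^2\leq(8C_0^2C_1)^{-2}.
\end{equation}
Let $E_p$ be the intersection of $W_p$ with the span of $(f_{p,i})_i$. Then
\begin{equation}\label{eqspan}
\operatorname{span}(f_{p,i})_i=\bc(p+\zeta_p)+E_p.
\end{equation}
Now apply Theorem \ref{thcomp} to $E=\bigoplus_{p\in\mathcal R_s}E_p$, with $m=n_s$ and with $n$ the last level reached. Call the outcome $n_{s+1}$ and $\mathcal R_{s+1}$. This completes the inductive step.

Let $p$ range over $\bigcup_s\mathcal R_s$, and fix an orthonormal basis $\mathcal O_p$ of each $E_p$. The space $H$ is the orthogonal sum of $V_0$ and the spaces $V_{n_{s+1}}\ominus V_{n_s}$. Hence $\bigcup_p(\{p\}\cup\mathcal O_p)$ is a $C_0$-Riesz basis of $H$. We modify it three times.

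First, the vectors $\zeta_p\in W_p$ are mutually orthogonal and have norm at most $1/(2C_0)$. By Lemma \ref{lempw}, $\bigcup_p(\{p+\zeta_p\}\cup\mathcal O_p)$ is a $2C_0$-Riesz basis.

Next, by \eqref{eqspan}, the families $\{p+\zeta_p\}\cup\mathcal O_p$ and $(f_{p,i})_i$ are bases of the same space, with constants $2C_0$ and $C_1$. The matrix that changes one into the other has norm at most $2C_0C_1$, and so does its inverse. Making these changes for all $p$ at once is a block diagonal change of coefficients. So the whole family $(f_{p,i})$ is a $4C_0^2C_1$-Riesz basis.

Finally, \eqref{eqtol}, the Cauchy--Schwarz inequality and Lemma \ref{lempw} show that $(e_{p,i})$ is an $8C_0^2C_1$-Riesz basis of $H$.
\end{proof}

\subsection{Riesz bases of exponentials}

We verify the hypothesis of Theorem \ref{thcrit} in a form that also covers real digits. Let $A\subset\br$, and let $\Gamma$ be the additive group that it generates. We say that $A$ is {\it modeled on $D$} if some homomorphism $\varphi:\Gamma\to\bz$ maps $A$ bijectively onto $D$. Let $a:D\to A$ be the inverse bijection. If $(\rho,A)$ is separated, the map $x\mapsto\sum_k\rho^ka(x_k)$ is a homeomorphism of $D^\bn$ onto $K$, and it identifies $L^2(\mu_{\rho,A})$ with $H$.

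\begin{proposition}\label{propcone}
Suppose that $A$ is modeled on $D$, that $(\rho,A)$ is separated, and that the sum of groups
\begin{equation}\label{eqdirect}
\bz+\rho\Gamma+\rho^2\Gamma+\cdots
\end{equation}
is direct. Let $\mathcal E:=\{e_\lambda\,|\,\lambda\in\bz\}$. Then $pp^*\in\mathcal C(\mathcal E)$ for every character $p$.
\end{proposition}

\begin{proof}
Let $\mathcal C^*$ be the closure of $\mathcal C(\mathcal E)$ in the weak-$*$ topology of the bounded operators. The dual of the compact operators is the trace class. So, by the Hahn--Banach theorem, every compact operator in $\mathcal C^*$ belongs to $\mathcal C(\mathcal E)$. It is therefore enough to show that $pp^*\in\mathcal C^*$. On bounded sets, the weak-$*$ topology is the weak operator topology.

Fix $n$ with $p\in V_n$. Let $\Gamma_n:=\rho\Gamma+\dots+\rho^n\Gamma$, a finitely generated free abelian group. For $\chi$ in the dual torus $\widehat\Gamma_n$, define $u_\chi\in V_n$ by
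$$u_\chi(x):=\chi\Big(\sum_{k=1}^n\rho^ka(x_k)\Big).$$
We may assume $p=v(s_1)\otimes\dots\otimes v(s_n)$. Since \eqref{eqdirect} is direct, the formula $\chi_p(\sum\rho^kg_k):=\exp(2\pi i\sum s_k\varphi(g_k))$ defines an element of $\widehat\Gamma_n$, and $u_{\chi_p}=p$.

Let $\nu_n$ be the image of $\mu=\mu_{\rho,A}$ under multiplication by $\rho^n$. Then $H=V_n\otimes L^2(\nu_n)$. In this factorization $e_\lambda=u_{\chi_\lambda}\otimes e_\lambda$, where $\chi_\lambda(\gamma):=e^{2\pi i\lambda\gamma}$.

Put $\ell:=\diam K$. For large $N>n$, let $R:=\lfloor(2\ell\rho^N)^{-1}\rfloor$ and $\omega_N(\lambda):=q^{N-n}R^{-1}(1-|\lambda|/R)_+$. Consider the multiple of the Fej\'er kernel
$$\Phi_N(t):=\sum_{\lambda\in\bz}\omega_N(\lambda)e^{2\pi i\lambda t}=q^{N-n}\Big(\frac{\sin\pi Rt}{R\sin\pi t}\Big)^2.$$
It satisfies
\begin{equation}\label{eqfejer}
0\leq\Phi_N(t)\leq q^{N-n}\min\{1,(2R\dist(t,\bz))^{-2}\},
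\end{equation}
and $\Phi_N(t)\geq4\pi^{-2}q^{N-n}$ for $|t|\leq\ell\rho^N$.

The support of $\nu_n$ has diameter at most $\ell$. It consists of $q^{N-n}$ pieces of equal measure and diameter $\ell\rho^N$, at mutual distances at least $\delta\rho^N$. So $\nu_n(I+\bz)=O(q^{n-N})$ for every interval $I$ of length $1/R$, uniformly in $n$ and $N$. Summing \eqref{eqfejer} over such intervals gives the first inequality below. Counting pairs of points in the same piece gives the second:
\begin{equation}\label{eqschur}
\sup_z\int\Phi_N(z-y)\,d\nu_n(y)\leq C_2,\qquad\iint\Phi_N(x-y)\,d\nu_n(x)\,d\nu_n(y)\geq\frac4{\pi^2}.
\end{equation}
Here $C_2$ does not depend on $n$ or $N$.

For $\gamma\in\Gamma_n$, define an operator on $L^2(\nu_n)$ by
$$T_{N,\gamma}:=\sum_{\lambda\in\bz}\omega_N(\lambda)\chi_\lambda(\gamma)\,e_\lambda e_\lambda^*.$$
Its kernel is $\Phi_N(x-y+\gamma)$, so $\|T_{N,\gamma}\|\leq C_2$ by Schur's test. Along a subsequence of $N$, the operators $T_{N,0}$ converge weakly to an operator $T^{(n)}$. By \eqref{eqschur}, $\|T^{(n)}\|\leq C_2$ and $\ip{T^{(n)}1}1\geq4/\pi^2$.

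We claim that $T_{N,\gamma}\to0$ weakly when $\gamma\neq0$. For $j\in\bz$, the directness of \eqref{eqdirect} shows that $j-\gamma\notin\sum_{k>n}\rho^k\Gamma$. By Lemma \ref{lemover}, $\nu_n(\rho^nK+j-\gamma)=0$. So, for $\nu_n$-almost every $x$, the point $x+\gamma$ lies outside the closed set $\rho^nK+\bz$. Since $q\rho\leq1$, we have $q^NR^{-2}\to0$. For such $x$, then, \eqref{eqfejer} gives $\int\Phi_N(x-y+\gamma)\,d\nu_n(y)\to0$. By \eqref{eqschur} and bounded convergence, $T_{N,\gamma}f\to0$ for every bounded $f$. The claim follows.

Let $w\geq0$ be a trigonometric polynomial on $\widehat\Gamma_n$. There is a finite expansion
$$w(\chi)u_\chi u_\chi^*=\sum_{\gamma\in\Gamma_n}\chi(\gamma)B_\gamma,\qquad B_0=\int w(\chi)u_\chi u_\chi^*\,d\chi,$$
with operators $B_\gamma$ on $V_n$. On $H$ we have
$$\sum_{\lambda\in\bz}\omega_N(\lambda)w(\chi_\lambda)\,e_\lambda e_\lambda^*=\sum_\gamma B_\gamma\otimes T_{N,\gamma}.$$
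The left side belongs to $\mathcal C(\mathcal E)$. Passing to the limit, $B_0\otimes T^{(n)}\in\mathcal C^*$. Letting $w$ run through an approximate identity at $\chi_p$, we get $pp^*\otimes T^{(n)}\in\mathcal C^*$, where the first factor acts on $V_n$.

Finally let $n\to\infty$. The operators $Q_n:=pp^*\otimes T^{(n)}/\ip{T^{(n)}1}1$ belong to $\mathcal C^*$, are uniformly bounded, and satisfy $P_nQ_nP_n=pp^*$ on $H$. Hence $Q_n\to pp^*$ weakly, and $pp^*\in\mathcal C^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmain}]
Take $A=D$. Then $\Gamma\subset\bz$, and \eqref{eqdirect} is direct because $\rho$ is transcendental. Apply Proposition \ref{propcone} and Theorem \ref{thcrit}.
\end{proof}

For consecutive digits, this decides the existence of a Riesz basis for every transcendental ratio.

\begin{corollary}\label{corcons}
Let $D=\{0,\dots,q-1\}$ and let $\rho\in(0,1)$ be transcendental. Then $L^2(\mu_{\rho,D})$ has a Riesz basis of exponentials if and only if $\rho<1/q$. It never has an orthonormal basis of exponentials.
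\end{corollary}

\begin{proof}
If $\rho<1/q$, then $\diam K=(q-1)\rho/(1-\rho)<1$. So the cells $\rho(d+K)$ are disjoint, and Theorem \ref{thmain} applies. If $\rho>1/q$, there is no Fourier frame, by \cite{WT26} or \cite{Wan26}. The last assertion follows from \cite{DHL14}, since $1/\rho$ is not an integer.
\end{proof}

\section{Other digits}

In this section the digits are arbitrary real numbers. Typical digits satisfy no additive relations, and then no spectral assumption on them is needed.

\begin{theorem}\label{threal}
Let $A\subset\br$ be modeled on a finite spectral set $D\subset\bz$ with at least two elements. Suppose that $\rho$ is transcendental over the field $\mathbb Q(A)$ and that $(\rho,A)$ is separated. Then $L^2(\mu_{\rho,A})$ has a Riesz basis of exponentials with integer frequencies, with bounds depending only on $D$.
\end{theorem}

\begin{proof}
A nontrivial relation in \eqref{eqdirect} would be a nonzero polynomial over $\mathbb Q(A)$ vanishing at $\rho$. So Proposition \ref{propcone} and Theorem \ref{thcrit} apply.
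\end{proof}

\begin{corollary}
Let $q\geq2$. For Lebesgue almost every $(\rho,a_1,\dots,a_q)$ such that $\rho$ and $A=\{a_1,\dots,a_q\}$ form a separated pair, $L^2(\mu_{\rho,A})$ has a Riesz basis of exponentials, with bounds depending only on $q$.
\end{corollary}

\begin{proof}
Outside a null set, $\rho,a_1,\dots,a_q$ are algebraically independent. Then $A$ is a free basis of $\Gamma$, so it is modeled on $\{0,\dots,q-1\}$.
\end{proof}

\begin{example}
Let $A=\{0,1,\sqrt2\}$ and let $\rho<1/5$ be transcendental. The pair is separated, and the map $m+n\sqrt2\mapsto m+2n$ shows that $A$ is modeled on $\{0,1,2\}$. So $\mu_{\rho,A}$ has a Riesz basis of exponentials.

On the other hand, $1+e^{2\pi it}+e^{2\pi i\sqrt2t}=0$ would force $3t$ and $3\sqrt2t$ to be nonzero integers. So the Fourier transform of $\mu_{\rho,A}$ has no real zeros, and {\it no two exponentials are orthogonal}.
\end{example}

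\section{Further remarks}

The assumption on $D$ in Theorem \ref{thmain} cannot be dropped. The following observation is a simple case of the dominated convergence argument of \cite{DLT26}; see also \cite{FSW26}.

\begin{proposition}\label{propzero}
Let $D\subset\bz$ be a finite set with at least two elements, and suppose that $\sum_{d\in D}e^{2\pi itd}$ has no real zero. If $(\rho,D)$ is separated, then $\mu_{\rho,D}$ has no Fourier frame.
\end{proposition}

\begin{proof}
Let $h\in L^2(D)$ be a unit vector orthogonal to $1$, and put $h_k(x):=h(x_k)$. The function $\theta(t):=\ip{v(t)}h/\ip{v(t)}1$ is continuous and periodic, and $\theta(0)=0$. Since $e_\lambda=\bigotimes_kv(\rho^k\lambda)$, we have
$$\ip{e_\lambda}{h_k}=\theta(\rho^k\lambda)\ip{e_\lambda}1.$$
For a frame, $\sum_\lambda|\ip{e_\lambda}1|^2$ is finite. Dominated convergence then gives $\sum_\lambda|\ip{e_\lambda}{h_k}|^2\to0$, although $\|h_k\|=1$. This contradicts the lower frame bound.
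\end{proof}

\begin{corollary}
Let $D\subset\bz$ have three elements, let $\rho$ be transcendental, and let $(\rho,D)$ be separated. Then $\mu_{\rho,D}$ has a Riesz basis of exponentials if and only if $D$ is spectral.
\end{corollary}

\begin{proof}
One direction is Theorem \ref{thmain}. Conversely, Proposition \ref{propzero} gives $t$ with $v(t)\perp1$. The entries of $v(t)$ are then the three cube roots of unity, up to a common factor. So $v(0),v(t),v(2t)$ are orthonormal.
\end{proof}

\begin{remark}
The bounds in Theorem \ref{thmain} are uniform in $\rho$. Thus $\mu_{1/3}$, which has no Fourier frame, is a weak limit of measures $\mu_\rho$ that have Riesz bases of exponentials with the same bounds. There is no contradiction, because we have no control over the size of the frequencies needed to approximate a given function. The sets $\Lambda$ are not explicit, since they come from the Hahn--Banach theorem and Theorem \ref{thmss}.
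\end{remark}

\begin{remark}
Two questions are left open. We do not know whether $D$ must be spectral in Theorem \ref{thmain} when $q\geq4$. Nor do we know whether $\mu_\rho$ has a Riesz basis of exponentials for some algebraic $\rho$ other than the numbers $1/(2k)$, for instance $\rho=2/5$. For algebraic $\rho$, the numbers $\rho^k\lambda$ satisfy a linear recurrence modulo $1$. The proof of Theorem \ref{thcomp} needs characters whose phases can be chosen independently in all coordinates.
\end{remark}

\end{document}
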